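\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bb}{\mathbf}
\newcommand{\cc}{\mathcal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\df}{def}

\title[Serre's problem in quasi-polynomially many variables]
{Serre's problem on Brauer classes\\ in quasi-polynomially many variables}
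\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the asymptotic formula in Serre's specialisation problem for every
finite group of Brauer classes whose polar components form a non-singular
system of total degree $\cc D$, in $n\ge\exp(C(\log 2\cc D)^2)$ variables.
Sofos treated certain classes of order two, with $n$ exponential in the degree.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Serre \cite{Serre} asked how often a Brauer class over a rational function
field specialises to zero. Let $\cc B$ be a finite subgroup of
$\Br\Q(T_1,\dots,T_n)$. Let $F_1,\dots,F_R\in\Z[T_1,\dots,T_n]$ define
distinct prime divisors $D_1,\dots,D_R$ of $\mathbb A^n_\Q$, outside which
$\cc B$ is unramified. The function to be estimated is
\[
N_{\cc B}(X)=\#\Big\{\bb x\in\Z^n\cap[-X,X]^n:\ \prod_{j=1}^RF_j(\bb x)\ne0,
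\ \ b(\bb x)=0\ \ \forall b\in\cc B\Big\}.
\]
Serre's large sieve argument bounds it by
$O(X^n(\log X)^{-\Delta(\cc B)})$, with $\Delta(\cc B)$ as in
Definition~\ref{d:delta}, and the problem is to decide whether this is sharp.

Particular families of conics were settled by Hooley \cite{Hooley}, Guo
\cite{Guo} and Friedlander--Iwaniec \cite{FI}, and general conjectures were
made in \cite{Loughran,LS,LRS}. Sofos \cite{Sofos} recently gave an
asymptotic formula for the class $\sum_{i=1}^r(f_i,g_i)$, when the $f_i,g_i$
have a common degree $d$, their top-degree parts form a non-singular system,
and
\begin{equation}\label{e:old}
n>d\,2^{d+1}r+2r.
\end{equation}
We remove the exponential dependence on $d$, and we allow arbitrary Brauer
classes and unequal degrees. Write $d_j=\deg F_j$, $\cc D=\sum_jd_j$, and
let $F_j^\natural$ be the top-degree part of $F_j$. Throughout, $R\ge1$ and
\[
d=\max\{2,d_1,\dots,d_R\},\qquad m=\lceil 8\log(3dR)\rceil .
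\]

\begin{theorem}\label{t:main}
Assume that $F_1^\natural,\dots,F_R^\natural$ form a non-singular system and
that
\begin{equation}\label{e:new}
n\ge 7R\binom{d+m}{m}.
\end{equation}
Then there is $c>0$ such that for $X\ge2$ we have
\begin{equation}\label{e:asymp}
N_{\cc B}(X)=\sigma(\cc B)\frac{X^n}{(\log X)^{\Delta(\cc B)}}
+O\Big(\frac{X^n}{(\log X)^{\Delta(\cc B)+c}}\Big),
\end{equation}
with $\sigma(\cc B)$ given in Remark~\ref{r:constant}. If the $F_j$ are
homogeneous and $N_{\cc B}$ is not identically zero, then $\sigma(\cc B)>0$.
\end{theorem}

A system of forms is non-singular if their gradients are linearly independent
at each common complex zero other than the origin.

\begin{definition}\label{d:delta}
Let $\partial_j$ be the residue map along $D_j$. Put
\[
\cc B_j=\partial_j(\cc B),\qquad \kappa_j=1/\#\cc B_j,\qquad
\Delta(\cc B)=\sum_{j=1}^R(1-\kappa_j).
\]
Following Loughran \cite{Loughran}, call a class $\beta$ \emph{subordinate}
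if it is unramified on $\mathbb A^n\setminus\bigcup_jD_j$ and
$\partial_j\beta\in\cc B_j$ for all $j$. Let $\cc S$ be the group of
subordinate classes modulo $\Br\Q$.
\end{definition}

\begin{remark}[Literature comparison]
As $\binom{d+m}m\le(d+1)^m$, the right side of \eqref{e:new} is
$d^{O(\log dR)}$. In the setting of \cite{Sofos} we have $R=2r$, so for fixed
$r$ the bound \eqref{e:old} is replaced by $d^{O(\log d)}$. For instance, if
$r=1$ and $d=1000$ then $2^{377}$ variables suffice, while \eqref{e:old} asks
for more than $2^{1010}$. For large $d$ the gain is exponential in $d$
throughout the range $r\le\exp(d/30)$. For small $d$, or for much larger $r$,
condition \eqref{e:old} remains the weaker one, and there our theorem is new
only in its generality.

The bound \eqref{e:old} comes from Rydin Myerson's form of the circle method
\cite{RM}, by way of Destagnol--Lyczak--Sofos \cite{DLS}, who treat the
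classes $(a,F_1\cdots F_R)$ with $a$ constant. Its factor $2^d$ is the cost of
repeated differencing. The same factor is present in the recent bound
$n\ge2^{d+1}-3$ of Diao--Wurzinger \cite{DW} for the zeros of one non-singular
form. Polynomial bounds are known for diagonal forms \cite[\S2]{DLS} and over
function fields \cite{HL}. We do not reach a polynomial bound here.
\end{remark}

\begin{remark}[Leading constant]\label{r:constant}
Write $\e(z)=\exp(2\pi iz)$. We shall obtain
\begin{equation}\label{e:sigma}
\sigma(\cc B)=C_0\sum_{\beta\in\cc S}\sigma_\infty(\beta)
\prod_p\frac{\sigma_p(\beta)}{(1-1/p)^{\Delta(\cc B)}},
\qquad C_0=\prod_{j=1}^R\frac{d_j^{\kappa_j-1}}{\Gamma(\kappa_j)},
\end{equation}
with the primes in increasing order. Here $\sigma_p(\beta)$ is the integral of
$\e(\inv_p\beta(\bb x))$ over those $\bb x\in\Z_p^n$ at which all of $\cc B$
vanishes, for the Haar probability measure. The factor $\sigma_\infty(\beta)$
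is the limit as $X\to\infty$ of $X^{-n}$ times the corresponding Lebesgue
integral over $[-X,X]^n$. If $\cc B$ is generated by $\sum_{i\le r}(f_i,g_i)$,
then $\cc S$ consists of the $2^r$ subsums of this class. So the $2^r$ Euler
products of \cite{Sofos} are indexed by the subordinate Brauer group, as
\cite{LRS} would suggest.
\end{remark}

\subsection{Interlude}
The following consequence for rational points is proved in
\S\ref{s:positive}. It gives the order of growth predicted in \cite{LS}.

\begin{theorem}\label{t:proj}
There is an absolute constant $C$ with the following property. Let
$U\subset\mathbb P^{n-1}_\Q$ be the complement of a strict normal crossings
divisor of degree $\cc D\ge1$, where $n\ge\exp(C(\log2\cc D)^2)$. Let
$\cc B\subset\Br U$ be a finite group that vanishes at some point of $U(\Q)$.
Then the number of such points of naive height at most $X$ is asymptotic to a
positive constant times $X^n(\log X)^{-\Delta(\cc B)}$.
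\end{theorem}

\subsection{Reprise}
We never count the solutions of an individual system $\bb F(\bb x)=\nu$. It is
enough to know the Hardy--Littlewood formula on average over $\nu$, and this
can be proved without differencing.
\begin{enumerate}
\item On a line, the values of a polynomial at $t$ and $t'$ agree modulo
$t-t'$. By Shearer's inequality, any lack of entropy in $\bb F(\bb x)$ is
therefore inherited by the coefficients of $\bb F$ along the line, whose
degrees are smaller by a constant factor on average. After $m$ steps almost
all the weight lies on linear forms, and these lack no entropy.
\item One further line removes the small remaining loss.
\item The character sum method gives the distribution in progressions of the
vectors $\nu$ at which $\cc B$ vanishes.
\end{enumerate}
The logarithmic number of steps in (1) has a parallel in Bourgain's treatment
of $(n,k)$ Besicovitch sets \cite{Bourgain}. Step (3) adapts
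\cite{HB,FK,FI}, and its link with subordinate classes is due to
Chan--Koymans--Rome \cite{CKR}. The passage from progressions to polynomial
values follows the plan of \cite{DLS,Sofos}.

\subsection{More general polynomials}
\begin{definition}
The rank $\rk\bb F$ is the least codimension in $\CC^n$ of a set
$\{\nabla G=\bb0\}$, where $G=\sum_{d_i=e}\lambda_iF_i^\natural$ for some
degree $e$ and some complex $\lambda_i$, not all zero. The empty set is given
codimension $n$.
\end{definition}

Our proofs use only the hypothesis
\begin{equation}\label{e:rank}
\rk\bb F\ge6R\binom{d+m}m .
\end{equation}
A \emph{weight} is a smooth function $w$ supported in $[-3,3]^n$, and $\|w\|$
is its $C^J$ norm, where $J=n+24R(\cc D+1)$. Put
\begin{align*}
S(\bb a,q)&=q^{-n}\sum_{\bb x\bmod q}\e(\bb a\cdot\bb F(\bb x)/q),&
\mathfrak S(\nu)&=\sum_{q\ge1}\sum_{\substack{\bb a\bmod q\\ \gcd(\bb a,q)=1}}
S(\bb a,q)\e(-\bb a\cdot\nu/q),\\
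I_w(\gamma)&=\int_{\R^n}w(\bb x)\e(\gamma\cdot\bb F^\natural(\bb x))\dd\bb x,&
\mathfrak J_w(\bb u)&=\int_{\R^R}I_w(\gamma)\e(-\gamma\cdot\bb u)\dd\gamma .
\end{align*}
For $\nu\in\Z^R$ write $\tilde\nu=(\nu_iX^{-d_i})_{i\le R}$.

\begin{theorem}\label{t:l1}
Assume \eqref{e:rank}. There is $\delta>0$ such that for all $X\ge2$ and all
weights $w$ supported in $[-2,2]^n$ we have
\[
\sum_{\nu\in\Z^R}\Big|\sum_{\substack{\bb x\in\Z^n\\ \bb F(\bb x)=\nu}}
w(\bb x/X)-X^{n-\cc D}\mathfrak S(\nu)\mathfrak J_w(\tilde\nu)\Big|
\ll\|w\|X^{n-\delta}.
\]
\end{theorem}

\begin{theorem}\label{t:general}
The conclusions of Theorem~\ref{t:main} hold whenever \eqref{e:rank} does.
\end{theorem}

Theorem~\ref{t:main} follows, because a non-singular system has
$\rk\bb F\ge n-R+1$. Indeed, suppose that a cone $\{\nabla G=\bb0\}$ has
dimension at least $R$, and that $\lambda_i\ne0$. The cone then contains a
non-zero common zero of the $F_j^\natural$ with $j\ne i$. By Euler's identity
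$G$ vanishes there, hence so does $F_i^\natural$, and the system is singular.

From now on we assume \eqref{e:rank} and take $X$ large. Implied constants may
depend on $\bb F$ and $\cc B$. Since $m\ge15$ we have
$\binom{d+m}m\ge68d$. Together with $8\log(3/2)>3$ this gives
\begin{equation}\label{e:numerics}
\rk\bb F\ge72d(R+4)+R,\qquad (2/3)^m\le(3dR)^{-3}.
\end{equation}

\section{Entropy along lines}

Given $\bb v_1,\dots,\bb v_m\in\Z^n$ and $0\le l\le m$, expand
\[
F_i(\bb y+t_1\bb v_1+\dots+t_l\bb v_l)
=\sum_{\bb j\in\Z_{\ge0}^l}F_{i,\bb j}(\bb y)\,\bb t^{\bb j}.
\]
Let $\cc F_l$ be the indexed family of the $F_{i,\bb j}$ with
$|\bb j|=j_1+\dots+j_l<d_i$. We call $e(F_{i,\bb j})=d_i-|\bb j|$ the
\emph{order} of $F_{i,\bb j}$. It is an upper bound for the degree.

We shall use the following fact, which one sees by intersecting a projective
closure with the hyperplane at infinity.
\begin{quote}
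$(*)$ The common zero set of polynomials of degree at most $k$ has dimension
at most that of the common zero set of their degree $k$ parts.
\end{quote}
Our first lemma is a quantitative relative of the universality theorem of
Kazhdan--Ziegler \cite{KZ}. Its proof uses Birch's restriction to a diagonal
\cite{Birch}.

\begin{lemma}\label{l:indep}
The $\bb v_k$ can be chosen so that the members of $\cc F_m$ of order $1$ have
linearly independent linear parts.
\end{lemma}

\begin{proof}
These linear parts are given by the vectors $\bb g_{i,\bb j}(\bb v)$ in
\[
\nabla F_i^\natural(t_1\bb v_1+\dots+t_m\bb v_m)
=\sum_{|\bb j|=d_i-1}\bb g_{i,\bb j}(\bb v)\,\bb t^{\bb j}.
\]
There are $M\le R\binom{d+m}m$ of them. If the lemma fails, they are dependent
for every $\bb v\in\CC^{nm}$. The subvariety
$\sum\xi_{i,\bb j}\bb g_{i,\bb j}(\bb v)=\bb0$ of
$\CC^{nm}\times\mathbb P^{M-1}$ then has dimension at least $nm$, so its fibre
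over some $\xi$ has dimension at least $nm-M+1$. Let $e$ be the largest $d_i$
for which some $\xi_{i,\bb j}\neq0$. By $(*)$, the cone
\[
\sum_{d_i=e}\sum_{\bb j}\xi_{i,\bb j}\,\bb g_{i,\bb j}(\bb v)=\bb0
\]
has codimension less than $M$. Choose $\bb a\in\CC^m\setminus\{\bb0\}$ so that
the numbers $\lambda_i=\sum_{\bb j}\xi_{i,\bb j}\binom{e-1}{\bb j}\bb a^{\bb j}$,
for $d_i=e$, are not all zero. On the $n$-dimensional subspace
$\bb v_k=a_k\bb x$ the cone is given by
$\sum_{d_i=e}\lambda_i\nabla F_i^\natural(\bb x)=\bb0$. Hence $\rk\bb F<M$,
contrary to \eqref{e:rank}.
\end{proof}

Fix such vectors. If $l<m$ and $G\in\cc F_l$ has order $e$, then
\begin{equation}\label{e:children}
G(\bb z+t\bb v_{l+1})=c_Gt^e+G_1(\bb z)t^{e-1}+\dots+G_e(\bb z),
\end{equation}
where $c_G$ is a constant and $G_j\in\cc F_{l+1}$ has order $j$. For
$\cc G\subset\cc F_l$ let $\cc G'\subset\cc F_{l+1}$ consist of all the $G_j$
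with $G\in\cc G$. We write $\cc G(\bb y)$ for the vector of values at $\bb y$.

Let $h(\cdot)$ denote Shannon entropy divided by $\log X$. Fix $B\ge1$. A
random vector $\bb y\in\Z^n\cap[-BX,BX]^n$ is \emph{$\eta$-spread} if
$h(\bb y)\ge n-\eta$. We write $A\lesssim A'$ for $A\le A'+O(\eta)+o(1)$ as
$X\to\infty$, where both error terms depend only on $\bb F$, the $\bb v_k$
and $B$.

Given $l<m$ and an $\eta$-spread $\bb y$, let $t$ be uniform on $\Z\cap[1,X]$
and independent of $\bb y$. Put $\bb z=\bb y-t\bb v_{l+1}$. Then
$h(\bb z)\ge h(\bb z\mid t)=h(\bb y)$, so $\bb z$ is $\eta$-spread for a
larger $B$. Also
\begin{equation}\label{e:tz}
h(t\mid\bb z)=h(\bb y)+h(t)-h(\bb z)\gtrsim1 .
\end{equation}

\begin{lemma}\label{l:line}
Let all members of $\cc G\subset\cc F_l$ have order $e$, and let $Z$ be any
function of $\bb z$. Then
\[
h(\cc G'(\bb z)\mid Z)\lesssim\frac{e+1}2\,h(\cc G(\bb y)\mid Z,t).
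\]
\end{lemma}

\begin{proof}
Let $\bb t=(t_0,\dots,t_e)$ consist of copies of $t$ that are conditionally
independent given $\bb z$. By \eqref{e:tz} we have
$h(\bb t\mid\bb z)\gtrsim e+1\ge h(\bb t)$. The mutual information of $\bb t$
and $\bb z$ is thus $\lesssim0$, and so
\begin{equation}\label{e:addt}
h(\cc G'(\bb z)\mid Z)\lesssim h(\cc G'(\bb z)\mid Z,\bb t).
\end{equation}
Put $V_i=\cc G(\bb z+t_i\bb v_{l+1})$. For each edge $\{i,k\}$ of the complete
graph on $\{0,\dots,e\}$, let $\xi_{ik}$ be the common residue of $V_i$ and
$V_k$ modulo $|t_i-t_k|$, with $\xi_{ik}=0$ if $t_i=t_k$. Let $\xi$ be the
collection of all $\xi_{ik}$.

Shearer's inequality \cite{CGFS} says that if each member of a collection of
random variables lies in two of a given list of subcollections, then twice the
joint entropy is at most the sum of the entropies of the subcollections. Each
edge has two ends, and given $\bb t$ the $\xi_{ik}$ at the vertex $i$ are
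functions of $V_i$. Therefore
\begin{equation}\label{e:shearer}
2h(\xi\mid Z,\bb t)\le\sum_{i=0}^eh(V_i\mid Z,t_i)
=(e+1)\,h(\cc G(\bb y)\mid Z,t).
\end{equation}

It remains to show that $h(\cc G'(\bb z)\mid\xi,\bb t)\lesssim0$. If the $t_i$
are distinct, let $g(\bb t)$ be the largest of the numbers $X/|t_i-t_k|$ and
$\gcd(t_i-t_k,t_i-t_{k'})$, with $i,k,k'$ distinct. Otherwise put
$g(\bb t)=X$. Then $\sum_{\bb t}g(\bb t)\ll X^{e+1}\log X$, and Jensen's
inequality gives
\[
\frac{\mathbb E\log g(\bb t)}{\log X}
\le\frac{\log\sum_{\bb t}g(\bb t)}{\log X}-h(\bb t)\lesssim0 .
\]
When the $t_i$ are distinct, $\xi$ determines $V_i$ modulo
$\operatorname{lcm}_{k\ne i}|t_i-t_k|\ge X^eg(\bb t)^{-e^2}$. The entries of
$V_i$ are $O(X^e)$, so there are $O(g(\bb t)^{O(1)})$ possibilities for
$V_0,\dots,V_e$. These determine $\cc G'(\bb z)$ by interpolation in
\eqref{e:children}. The same bound on the number of possible $\cc G'(\bb z)$
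is trivial when two $t_i$ coincide. Hence
$h(\cc G'(\bb z)\mid\xi,\bb t)\lesssim0$, and the lemma follows from
\eqref{e:addt} and \eqref{e:shearer}.
\end{proof}

The factor $(e+1)/2$ equals $(1+\dots+e)/e$, so the lemma compares the entropy
deficits
\[
\df\cc G(\bb y)=\sum_{G\in\cc G}e(G)-h(\cc G(\bb y))
\]
with no loss. This allows us to iterate it.

\begin{proposition}\label{p:deficit}
For $0\le l\le m$, every $\cc G\subset\cc F_l$ and every $\eta$-spread
$\bb y$ we have
\[
\df\cc G(\bb y)\lesssim(2/3)^{m-l}\sum_{G\in\cc G}e(G)(e(G)-1).
\]
\end{proposition}

\begin{proof}
We use downward induction on $l$, for all $B$ at once. Let $l=m$, and suppose
that $\cc G$ has $k$ members of order $1$. By Lemma~\ref{l:indep}, their
values and $n-k$ suitable coordinates determine $\bb y$. Thus
$h(\cc G(\bb y))\gtrsim k$, which suffices because $e\le e(e-1)$ for $e\ge2$.

Now let $l<m$. Let $\cc G_e$, $\cc G_{<e}$ and $\cc G_{\le e}$ be the
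subfamilies of $\cc G$ with the indicated orders. Put
$E_e=\df(\cc G_{\le e})'(\bb z)$, so that $E_0=0$. Apply Lemma~\ref{l:line} to
$\cc G_e$ with $Z=(\cc G_{<e})'(\bb z)$. Since $Z$ and $t$ determine
$\cc G_{<e}(\bb y)$, we get
\[
e\,\#\cc G_e-h(\cc G_e(\bb y)\mid\cc G_{<e}(\bb y))
\lesssim\frac2{e+1}(E_e-E_{e-1}).
\]
By the chain rule, $\df\cc G(\bb y)\lesssim\sum_{e\le d}\frac2{e+1}(E_e-E_{e-1})$.
Each $E_e$ with $e\ge1$ has a positive total coefficient in this sum, because
$2/(e+1)$ decreases. We may therefore replace $E_e$ by its inductive upper
bound
\[
(2/3)^{m-l-1}\sum_{G\in\cc G_{\le e}}\sum_{j=1}^{e(G)}j(j-1).
\]
The identity $\frac2{e+1}\sum_{j\le e}j(j-1)=\frac23e(e-1)$ completes the
induction.
\end{proof}

Put $\theta=1/(48R^2)$ and $\cc E=\sum_id_i(d_i+1)/2$. Call
$\bb y\in\Z^n\cap[-BX,BX]^n$ \emph{bad} if more than $X^{n-\cc E+\theta}$
points $\bb y'$ of this set satisfy $\cc F_1(\bb y')=\cc F_1(\bb y)$, and
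\emph{good} otherwise.

\begin{corollary}\label{c:bad}
There is $\eta>0$ such that, for large $X$, at most $X^{n-\eta}$ points are
bad.
\end{corollary}

\begin{proof}
Otherwise a uniformly chosen bad point $\bb y$ is $\eta$-spread. The vector
$\cc F_1(\bb y)$ takes $O(X^{\cc E-\theta})$ values, so
$\df\cc F_1(\bb y)\ge\theta-o(1)$. But Proposition~\ref{p:deficit} and
\eqref{e:numerics} give
\[
\df\cc F_1(\bb y)\lesssim(2/3)^{m-1}Rd^3/3\le1/(54R^2).
\]
This is a contradiction for small $\eta$ and large $X$.
\end{proof}

\section{Local estimates}

The usual bounds for $S(\bb a,q)$ and $I_w(\gamma)$ also come from
differencing, so they too must be replaced. The next lemma is a crude
analogue, uniform in the place, of the bounds for log canonical thresholds in
\cite{dFEM}. We prove it with an auxiliary polynomial, in the manner of
Stepanov. For a place $v$ let $|\cdot|$ be the $v$-adic maximum norm. Put
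$\cc O_p=\Z_p$ and $\cc O_\infty=[-3,3]$.

\begin{lemma}\label{l:sublevel}
Uniformly in $v$, in $\gamma\in\Q_v^R\setminus\{0\}$ and in $\rho>0$, the set
\[
\{\bb x\in\cc O_v^n:|\nabla(\gamma\cdot\bb F)(\bb x)|\le\rho|\gamma|\}
\]
has measure $O(\rho^{3(R+4)})$. The same holds for $\bb F^\natural$.
\end{lemma}

\begin{proof}
As $\rk\bb F^\natural=\rk\bb F$, it is enough to treat $\bb F$. Put
$s=72d(R+4)$. All constants below are independent of $v$.

\emph{Slicing.} For a degree $e$ write
$G_\lambda=\sum_{d_i=e}\lambda_iF_i^\natural$. By \eqref{e:numerics}, the
union over $\lambda\ne0$ of the cones $\{\nabla G_\lambda=\bb0\}$ has
dimension at most $n-s$. So a general integer $n\times s$ matrix $A$ satisfies
$\nabla G_\lambda(A\bb u)\ne\bb0$ for all non-zero complex $\lambda$ and
$\bb u$. The pairs $([\lambda],[\bb u])$ form a variety of dimension less than
$2s$. Hence, for general $\bb h_1,\dots,\bb h_{2s}\in\Z^n$, the forms
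\[
\Psi_k(\bb u)=\bb h_k\cdot\nabla G_\lambda(A\bb u)\qquad(1\le k\le2s)
\]
have no common zero $\bb u\ne\bb0$, for any $e$ and any $\lambda\ne0$.

By Macaulay's bound, the linear map $(f_k)\mapsto\sum_kf_k\Psi_k$ is onto the
forms of degree $s(d-1)$. Its maximal minors are therefore integer forms in
$\lambda$ with no common non-trivial zero. By the Nullstellensatz, if
$\lambda$ has entries in $\Q_v$ and $|\lambda|=1$, then one of these minors is
$\gg1$ in absolute value, and is a unit if $v$ is a large prime. By Cramer's
rule,
\begin{equation}\label{e:macaulay}
\text{each monomial of degree $s(d-1)$ equals $\textstyle\sum_kf_k\Psi_k$,
for forms $f_k$ with coefficients $O(1)$.}
\end{equation}
For $|\bb x_0|\ll1$ put
$\Phi_k(\bb u)=\bb h_k\cdot\nabla(\gamma\cdot\bb F)(\bb x_0+A\bb u)$. By
Fubini's theorem it suffices to bound the measure of
\[
\cc Z=\{\bb u\in\Q_v^s:|\bb u|\le1,\ |\Phi_k(\bb u)|\le C\rho|\gamma|\ \ \forall k\}
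\]
for a fixed $C$, uniformly in $\bb x_0$.

\emph{A dominant degree.} Let $K$ be a large constant and let
$\gamma^{(e)}=(\gamma_i)_{d_i=e}$. Consider $T=K^2,K^4,\dots,K^{2d^2}$. For
$e\ne e'$, at most one of these $T$ makes $|\gamma^{(e)}|T^e$ and
$|\gamma^{(e')}|T^{e'}$ non-zero with ratio in $(1/K,K)$. So for some such $T$
and some $e$ we have $|\gamma^{(e)}|T^e\ge K|\gamma^{(e')}|T^{e'}$ for all
$e'\ne e$. Rescale $\gamma$ so that $\lambda=\gamma^{(e)}$ has $|\lambda|=1$.
Then $|\gamma|\le T^d$.

Let $\cc A$ be the Banach algebra of power series
$f=\sum f_{\bb a}\bb u^{\bb a}$ over $\Q_v$ for which
$\|f\|_T=\sum|f_{\bb a}|T^{|\bb a|}$ is finite. With constants independent
of $K$, we have
\[
\|\Phi_k-\Psi_k\|_T\ll T^{e-2}+\sum_{e'\ne e}|\gamma^{(e')}|T^{e'-1}
\ll T^{e-1}/K.
\]

\emph{Division.} Applying \eqref{e:macaulay} one monomial at a time gives a
linear map $f\mapsto(g,f_1,\dots,f_{2s})$ on $\cc A$ with
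$f=g+\sum f_k\Psi_k$. Here $g$ is the part of $f$ of degree less than
$s(d-1)$, and $\|f_k\|_T\ll T^{1-e}\|f\|_T$. The operator
$f\mapsto g+\sum f_k\Phi_k$ differs from the identity by $O(1/K)$. Fix $K$ so
large that its inverse has norm at most $2$. We can then divide by the
$\Phi_k$ in place of the $\Psi_k$. Doing so $s$ times yields
\[
f=\sum_{|\bb b|<s}g_{\bb b}\Phi^{\bb b}+\sum_{|\bb b|=s}f_{\bb b}\Phi^{\bb b},
\qquad\deg g_{\bb b}<s(d-1),\quad\|f_{\bb b}\|_T\ll\|f\|_T,
\]
where $\bb b\in\Z_{\ge0}^{2s}$ and everything is linear in $f$. The
$g_{\bb b}$ have at most
$\binom{3s}s\binom{sd}s<8^s(3d)^s=(24d)^s$ coefficients in total. So they all
vanish for some non-zero polynomial $f$ of degree less than $24d$ in each
variable. Scale $f$ so that its largest coefficient has absolute value $1$.
Then $|f|\ll\rho^s$ on $\cc Z$.

\emph{Conclusion.} We have
$\int_{|\bb u|\le1}|f|^{-1/(24d)}\dd\bb u\ll1$. In one variable, this follows
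by splitting $f$ into fewer than $24d$ linear factors over
$\overline{\Q}_v$ and using H\"older's inequality. The general case follows by
integrating one variable at a time. Thus $\cc Z$ has measure
$O(\rho^{s/(24d)})$, as required.
\end{proof}

\begin{lemma}\label{l:local}
For $\gcd(\bb a,q)=1$ and every weight $w$ we have
\[
S(\bb a,q)\ll q^{-R-3},\qquad I_w(\gamma)\ll\|w\|(1+|\gamma|)^{-R-4}.
\]
\end{lemma}

\begin{proof}
By multiplicativity, the first bound follows if $S(\bb a,p^k)\ll p^{-k(R+4)}$.
Let $k\ge2$. Writing $\bb x=\bb x_0+p^{\lceil k/2\rceil}\bb x_1$ and summing
over $\bb x_1$ bounds $|S(\bb a,p^k)|$ by the measure in
Lemma~\ref{l:sublevel}, with $\gamma=\bb a$ and
$\rho=p^{-\lfloor k/2\rfloor}\le p^{-k/3}$.

For $k=1$ we may take $p$ large. The top-degree part of $\bb a\cdot\bb F$
modulo $p$ is then some $G_\lambda$, and the sum vanishes if this is linear.
Otherwise the $\Psi_k$ have no common non-trivial zero over
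$\overline{\mathbb F}_p$, since one of the minors above is a unit. So
$\{\nabla G_\lambda=\bb0\}$ has codimension at least $s$ over
$\overline{\mathbb F}_p$. Katz \cite[Theorem 4]{Katz} showed that this
condition, with $p>d$, implies $S(\bb a,p)\ll_{n,d}p^{-s/2}$, which is enough.

For the integral, let $|\gamma|\ge1$ and $\rho=|\gamma|^{-1/3}$. Insert a
smooth cut-off in $\nabla(\gamma\cdot\bb F^\natural)/(\rho|\gamma|)$, whose
derivatives of order $j$ are $O(\rho^{-j})$. The part where the gradient is
$O(\rho|\gamma|)$ is covered by Lemma~\ref{l:sublevel}. In the other part each
integration by parts gains a factor $O(\rho^{-2}|\gamma|^{-1})=O(\rho)$, and
we integrate by parts $3(R+4)$ times.
\end{proof}

In particular, $\mathfrak S$ is bounded, and its terms with $q>Y$ contribute
$O(1/Y)$. We have $\mathfrak S=\prod_p\mathfrak S_p$, where
$\mathfrak S_p=1+O(p^{-2})$ is the density on $\Z_p^R$ of the image of Haar
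measure under $\bb F$. Likewise $\mathfrak J_w$ is the density of the image of
$w(\bb x)\dd\bb x$ under $\bb F^\natural$. It has bounded support, and its
$C^1$ norm is $O(\|w\|)$.

\section{Character sums}

We first show that $\cc B$ comes from the torus $\mathbb G_m^R$. For purity
and the basic properties of residues we refer to \cite{CTS}.

\begin{lemma}\label{l:brauer}
Every class unramified on $\mathbb A^n\setminus\bigcup_jD_j$ is obtained, by
substituting $\nu_j=F_j$, from exactly one expression
\begin{equation}\label{e:class}
b=b_0+\sum_j(\chi_j,\nu_j)+\sum_{j<k}\varepsilon_{jk}\,(\nu_j,\nu_k).
\end{equation}
Here $b_0\in\Br\Q$, the $(\chi_j,\nu_j)$ are cyclic algebras with
$\chi_j\in H^1(\Q,\Q/\Z)$, the $(\nu_j,\nu_k)$ are quaternion algebras, and
$\varepsilon_{jk}=\varepsilon_{kj}\in\Z/2\Z$.
\end{lemma}

\begin{proof}
Take at most three of the $F_j$, and let $V\subset\mathbb P^n_{\overline\Q}$
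be cut out by their homogenisations. By $(*)$, the gradients of their
top-degree parts are dependent only on a cone of codimension at least
$\rk\bb F-2$. The locus in $V$ where the Jacobian drops rank meets the
hyperplane at infinity within the projectivisation of this cone, so it has
dimension at most $n-\rk\bb F+2$. Hence $V$ and its section at infinity are
complete intersections, regular in codimension $3$. In particular they are
normal and connected, so integral.

By Grothendieck's theorems \cite[XI 3.14, XII 3.7]{SGA2}, such a variety $V$
is locally factorial, with Picard group generated by the hyperplane class.
It follows that the coordinate ring of $D_j$ over $\overline\Q$ is factorial,
that its units are constant, and that the $F_k$ with $k\ne j$ are pairwise
non-associate primes in it.

Let $D_j^\circ$ be the smooth locus of $D_j\setminus\bigcup_{k\ne j}D_k$.
Kummer theory now gives
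\[
H^1(D^\circ_{j,\overline\Q},\Q/\Z)=\bigoplus_{k\ne j}\Q/\Z(-1),
\]
and the Galois invariants of $\Q/\Z(-1)$ are $\Z/2\Z$. The residue of our
class along $D_j$ lies in $H^1(D_j^\circ,\Q/\Z)$. It is therefore uniquely of
the form $\chi_j+\sum_{k\ne j}\varepsilon_{jk}[F_k]$, where $[F_k]$ is the
class of the cover given by $\sqrt{F_k}$. The second residues along
$D_j\cap D_k$ sum to zero \cite{BO}, so $\varepsilon_{jk}=\varepsilon_{kj}$.
Subtracting the corresponding algebras leaves a class in
$\Br\mathbb A^n_\Q=\Br\Q$.
\end{proof}

We regard $\cc B$ as a group of expressions \eqref{e:class}, and $\cc S$ as
the group of those with $b_0=0$ whose $j$th residue lies in $\cc B_j$ for all
$j$. Write $b_v(\nu)=\e(\inv_vb(\nu))$ and $\Delta=\Delta(\cc B)$. An element
of $\cc B_j$ is a pair $\rho=(\chi,(\varepsilon_k(\rho))_{k\ne j})$. We view
$\chi$ as a Dirichlet character, and put
\[
\rho(a;\nu)=\chi(a)\prod_{k\ne j}\Big(\frac{\nu_k}a\Big)^{\varepsilon_k(\rho)}.
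\]
Let $W_0$ be divisible by $8$, by the conductors of all these $\chi$, and by
the primes that ramify in $b_0$ for some $b\in\cc B$. Let
$\Omega_p=\{\nu\in\Z_p^R:p^2\nmid\nu_1\cdots\nu_R\}$. For $p\nmid W_0$,
$\nu\in\Omega_p$ and $b\in\cc B\cup\cc S$, the formula for tame symbols, with
the appropriate sign convention for $\chi$, reads
\begin{equation}\label{e:tame}
b_p(\nu)=\begin{cases}1,&p\nmid\nu_1\cdots\nu_R,\\
(\partial_jb)(p;\nu),&p\mid\nu_j.\end{cases}
\end{equation}

Let $\cc B_j^0\subset\cc B_j$ be the subgroup on which all $\varepsilon_k$
vanish, and let $\cc R_j$ be a set of coset representatives. Let $g_j$ be the
multiplicative function supported on square-free integers coprime to $W_0$
with
\[
g_j(p)=\kappa_j\sum_{\chi\in\cc B_j^0}\chi(p)\in[0,1].
\]
For $\beta\in\cc S$ put $K_{v,\beta}(\nu)=\beta_v(\nu)$ if $b_v(\nu)=1$ for
all $b\in\cc B$, and $K_{v,\beta}(\nu)=0$ otherwise. In the second case of
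\eqref{e:tame}, orthogonality gives
\begin{equation}\label{e:detect}
K_{p,\beta}(\nu)=K_{p,0}(\nu)=g_j(p)\sum_{\rho\in\cc R_j}\rho(p;\nu).
\end{equation}
Let $\lambda_{p,\beta}$ be the complex measure
$(1-1/p)^{-\Delta}K_{p,\beta}(\nu)\dd\nu$ on $\Z_p^R$. For $p\nmid W_0$ it is
non-negative on $\Omega_p$, where its mass is
\[
A_p=\Big(1-\frac1p\Big)^{R-\Delta}\Big(1+\frac{g_1(p)+\dots+g_R(p)}p\Big),
\]
and its total variation outside $\Omega_p$ is $O(p^{-2})$. Since
$R-\Delta=\sum_j\kappa_j$, the product of the $A_p$ converges to a positive
limit. In particular, the product of the total variations of the
$\lambda_{p,\beta}$ is bounded.

Put $L=\log X$. We need two analytic inputs. The first is the bound
\cite[Lemma 2]{FI}
\begin{equation}\label{e:bilinear}
\sum_{a\le M}\sum_{a'\le N}x_ay_{a'}\Big(\frac a{a'}\Big)
\ll(MN^{5/6}+M^{5/6}N)(\log3MN)^{7/6}
\end{equation}
for coefficients of modulus at most $1$ supported on odd square-free integers.
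The second is the following lemma.

\begin{lemma}\label{l:lsd}
Fix $A\ge1$. Let $W\le L^A$ be a multiple of $W_0$ and let
$X^{1/A}\le x\le X^A$.
\begin{enumerate}
\item If a character $\psi$ modulo $W$ is not induced by a member of
$\cc B_j^0$, and $1\le M\le X^A$, then
$\sum_{a\le x,\,\gcd(a,M)=1}g_j(a)\psi(a)\ll_A xL^{-A}$.
\item For $\gcd(c,W)=1$ we have
\[
\sum_{\substack{a\le x\\a\equiv c\bmod W}}g_j(a)
=\frac{x(\log x)^{\kappa_j-1}}{\varphi(W)\Gamma(\kappa_j)}
\Big\{\sum_{\chi\in\cc B_j^0}\chi(c)\prod_p\Big(1-\frac1p\Big)^{\kappa_j}
\Big(1+\frac{1_{p\nmid W}\,g_j(p)}p\Big)+O_A(L^{-3/4})\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Landau--Selberg--Delange theorem \cite[Theorem 13.2]{Kouk}. Let $f$
be multiplicative with $|f|\le1$, and suppose that
$\sum_{p\le y}f(p)\log p=\kappa y+O_C(y(\log y)^{-C})$ for all $y\ge Q$ and
all $C$, where $0\le\kappa\le1$. For fixed $N$ and $\log x\ge(\log Q)^2$, the
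theorem gives
\[
\sum_{a\le x}f(a)=x\sum_{0\le i<N}c_i\frac{(\log x)^{\kappa-i-1}}{\Gamma(\kappa-i)}
+O\big(x(\log Q)^{N+1}(\log x)^{\kappa-N-1}\big),
\]
with $c_0=\prod_p(1-1/p)^\kappa\sum_{k\ge0}f(p^k)p^{-k}$.

Take $Q=\exp(L^{1/8})$, and let $f$ be $g_j\psi$ restricted to integers
coprime to $M$. The primes dividing $M$ contribute $O(L)$ to the sum over $p$.
By the Siegel--Walfisz theorem the hypothesis holds with $\kappa=0$ in case
(1), and then all main terms vanish. If $\psi$ is induced from $\cc B_j^0$,
then $\psi=1$ on the integers coprime to $W$ in the support of $g_j$, and
$\kappa=\kappa_j$. Taking $N=M=1$ for these $\psi$ and using orthogonality
gives (2).
\end{proof}

Let $k(\nu)$ be the indicator function of those $\nu\in(\Z\setminus\{0\})^R$
at which all of $\cc B$ vanishes. By the Hasse principle for $\Br\Q$ we have
$k=\prod_vK_{v,0}$ on $(\Z\setminus\{0\})^R$.

\begin{proposition}\label{p:prog}
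Fix $B\ge1$. For all boxes $\cc I\subset[-B,B]^R$, all $q\le L$ and all
$\bb a\in\Z^R$,
\[
\frac{L^\Delta}{X^{\cc D}}
\sum_{\substack{\tilde\nu\in\cc I\\ \nu\equiv\bb a\bmod q}}k(\nu)
=C_0\sum_{\beta\in\cc S}\int_{\cc I}K_{\infty,\beta}(\bb u)\dd\bb u\,
\prod_p\lambda_{p,\beta}(\bb a+q\Z_p^R)+O_B(L^{-1/2}).
\]
\end{proposition}

\begin{proof}
By inclusion--exclusion we may suppose that the box is $0<s_j\nu_j\le x_j$,
for signs $s_j$. We may also suppose that $x_j\ge X^{d_j}L^{-R-1}$, since
otherwise both sides are $O(1/L)$.

\emph{Step 1: small primes and square factors.} Write $\nu_j=s_ju_jn_j$, where
$u_j$ is the part of $|\nu_j|$ composed of primes $p$ with $p\mid qW_0$ or
$p^2\mid\nu_1\cdots\nu_R$. Put $U=u_1\cdots u_R$ and $W=qW_0U$. The vectors
$\bb u$ that occur are those for which the part of $U$ coprime to $qW_0$ is
square-full. Given $\bb u$, the condition on $\bb n$ is that $n_1\cdots n_R$
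be square-free and coprime to $W$. An Euler product shows that
\begin{equation}\label{e:usum}
\sum_{\bb u}U^{-2/3}\ll q^{1/4}\le L^{1/4}.
\end{equation}
Each $\bb u$ accounts for $O(X^{\cc D}/U)$ vectors $\nu$, so we may discard
those with $U>L^{3R+6}$.

Fix $\bb u$, and fix invertible classes $n_j\equiv c_j\bmod W$ compatible with
$\nu\equiv\bb a\bmod q$. These data determine $b_v(\nu)$ for every
$v\mid W\infty$ and $b\in\cc B\cup\cc S$. By \eqref{e:detect},
\begin{equation}\label{e:expand}
k(\nu)=\prod_{v\mid W\infty}K_{v,0}(\nu)\prod_jg_j(n_j)
\sum_{(a_I)}\ \prod_{I=(j,\rho)}\rho(a_I;\nu).
\end{equation}
Here $I$ runs over the pairs $(j,\rho)$ with $\rho\in\cc R_j$, and the sum is
over the factorisations $n_j=\prod_\rho a_{(j,\rho)}$.

\emph{Step 2: oscillation.} Call a contribution negligible if it is
$O(X^{\cc D}L^{-A})$, where $A$ can be made as large as we wish. The terms
with some $n_j\le X^{1/2}$ are negligible. In the others, let
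$I_j=(j,\rho_j)$ index the largest factor of $n_j$, which exceeds a fixed
power of $X$. We fix $I_1,\dots,I_R$, and we fix every $a_I$ modulo $W$. This
creates $L^{O(1)}$ subsums.

Call $(j,\rho)$ and $(j',\rho')$ \emph{linked} if $j\ne j'$ and
$\varepsilon_{j'}(\rho)\ne\varepsilon_j(\rho')$. By quadratic reciprocity, in
each subsum the last product in \eqref{e:expand} is a constant times the
product of the symbols $(\frac{a_I}{a_{I'}})$ over linked pairs $\{I,I'\}$.
Each symbol may be taken either way up. Let $\cc L$ be the set of indices
linked to some $I_j$, and let $Y$ be a large power of $L$.

Suppose first that $a_I>Y$ for some $I\in\cc L$. Partition the terms according
to the first such $I$ in a fixed ordering, and choose $I_j$ linked to it. The
variables $a_I$ and $a_{I_j}$ are factors of different coordinates of $\bb n$.
Once all other variables are fixed, the conditions on these two are therefore
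independent, apart from their coprimality, which the Jacobi symbol detects. By
\eqref{e:bilinear} the total contribution is
$O(X^{\cc D}L^{O(1)}Y^{-1/6})$, which is negligible.

Suppose next that $a_I\le Y$ for all $I\in\cc L$, and that these are not all
$1$. Fix them, and choose $j$ so that the product $P$ of the variables linked
to $I_j$ exceeds $1$. Then $P\le L^{O(1)}$ is square-free and coprime to $W$.
Fix every variable except $a_{I_j}$, and detect its class modulo $W$ by
characters. Each resulting character modulo $WP$ has conductor divisible by
$P$. By Lemma~\ref{l:lsd}(1) the contribution is negligible.

In the remaining terms $a_I=1$ for all $I\in\cc L$. Then no two $I_j$ are
linked, so $\rho_1,\dots,\rho_R$ are the residues of some $\beta\in\cc S$. If
$\rho\in\cc R_j\setminus\{\rho_j\}$, then for some $j'$ we have
$\varepsilon_{j'}(\rho)\ne\varepsilon_{j'}(\rho_j)=\varepsilon_j(\rho_{j'})$,
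and so $(j,\rho)\in\cc L$. Hence $a_{I_j}=n_j$ for all $j$. By \eqref{e:tame}
and global reciprocity,
\begin{equation}\label{e:recip}
\prod_j\rho_j(n_j;\nu)=\prod_{p\nmid W}\beta_p(\nu)
=\prod_{v\mid W\infty}\overline{\beta_v(\nu)} .
\end{equation}
Let $\cc S'$ be the set of $\beta\in\cc S$ with $\partial_j\beta\in\cc R_j$
for all $j$. Up to a negligible error, the sum of \eqref{e:expand} over
$\bb n$ is therefore
\[
\Sigma\cdot\sum_{\beta\in\cc S'}\prod_{v\mid W\infty}K_{v,-\beta}(\nu),
\qquad\text{where}\quad
\Sigma=\sum_{\substack{n_j\le x_j/u_j\\n_j\equiv c_j\bmod W}}
\mu^2(n_1\cdots n_R)\prod_jg_j(n_j).
\]

\emph{Step 3: the sum $\Sigma$.} Its summand is the Dirichlet convolution of
$\prod_jg_j(n_j)$ with the multiplicative function $f(\bb l)$ whose generating
series at $p$ is
\[
\Big(1+\sum_jg_j(p)z_j\Big)\prod_j(1+g_j(p)z_j)^{-1}.
\]
There are no linear terms, so $\sum|f(\bb l)|(l_1\cdots l_R)^{-2/3}$
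converges, and we may truncate $l_1\cdots l_R$ at a large power of $L$. On the
support of $f$ we have $\chi(l_j)=1$ for all $\chi\in\cc B_j^0$. Thus
Lemma~\ref{l:lsd}(2) gives
\[
\Sigma=\frac{C_0\,x_1\cdots x_R}{U\varphi(W)^RL^\Delta}
\Big\{\prod_j\sum_{\chi\in\cc B_j^0}\chi(c_j)\cdot
\prod_{p\mid W}\Big(1-\frac1p\Big)^{R-\Delta}\prod_{p\nmid W}A_p
+O(L^{-3/4})\Big\}.
\]
By \eqref{e:usum}, the error terms summed over $\bb c$ and $\bb u$ give
$O(X^{\cc D}L^{-\Delta-1/2})$.

\emph{Step 4: the constant.} Every member of $\cc S$ is uniquely the sum of a
member of $\cc S'$ and a class $\sum_j(\chi_j,\nu_j)$ with
$\chi_j\in\cc B_j^0$. By \eqref{e:recip} for the latter classes, the sums over
$\chi$ turn the sum over $\cc S'$ into one over $\cc S$. We may then replace
$-\beta$ by $\beta$.

The conditions $\nu_j\in s_ju_j(c_j+W\Z_p)$ define a subset of
$\prod_{p\mid W}\Z_p^R$ of measure $1/(UW^R)$. Summing over $\bb c$, the main
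term for $\bb u$ becomes
\[
\frac{C_0\,x_1\cdots x_R}{L^\Delta}\sum_{\beta\in\cc S}K_{\infty,\beta}(\bb s)
\prod_p\lambda_{p,\beta}(\Omega_p(\bb u)).
\]
Here $\Omega_p(\bb u)=\{\nu\in\bb a+q\Z_p^R:v_p(\nu_j)=v_p(u_j)\ \forall j\}$
if $p\mid W$, and $\Omega_p(\bb u)=\Omega_p$ otherwise. The product over $p$
is $O(1/U)$, so by \eqref{e:usum} we may restore the $\bb u$ with
$U>L^{3R+6}$. For each $p$ the possible sets $\Omega_p(\bb u)$ partition
$\bb a+q\Z_p^R$, up to a null set. Summing over $\bb u$ therefore gives the
stated Euler product.
\end{proof}

\section{Circle method}

In this section we prove Theorem~\ref{t:l1}. Put $P=X^{1/(24R)}$ and
\[
S_w(\alpha)=\sum_{\bb x\in\Z^n}w(\bb x/X)\e(\alpha\cdot\bb F(\bb x)).
\]
Let $\mathfrak M(Z)$ be the set of $\alpha\in(\R/\Z)^R$ for which there are
$q\le Z$ and $\bb a$ with $|\alpha_i-a_i/q|\le ZX^{-d_i}$ for all $i$. Let
$\mathfrak N(Z)$ be the larger set in which this is required only when
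$d_i\ge2$. For real numbers and vectors, $\|\cdot\|$ is the distance to the
nearest integer point.

\begin{lemma}\label{l:major}
For $Z\in\{P,P^2\}$, every weight $w$ and every $\nu\in\Z^R$ we have
\begin{align*}
\int_{\mathfrak N(Z)}|S_w(\alpha)|\dd\alpha&\ll\|w\|X^{n-\cc D},\\
\int_{\mathfrak N(Z)}S_w(\alpha)\e(-\alpha\cdot\nu)\dd\alpha
&=X^{n-\cc D}\big(\mathfrak S(\nu)\mathfrak J_w(\tilde\nu)+O(\|w\|/P)\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\alpha\in\mathfrak N(Z)\setminus\mathfrak M(Z^2)$, with denominator $q$,
and put $\xi=\sum_{d_i=1}\alpha_i\nabla F_i$. The gradients of the linear
$F_i$ are independent, so $\alpha\notin\mathfrak M(Z^2)$ forces
$\|q\xi\|\gg qZ^2/X$. On a class $\bb x=\bb x_0+q\bb y$, the summand of $S_w$
is $\e(q\xi\cdot\bb y)$ times a function of $\bb y$ whose derivatives of order
$J$ are $O(\|w\|(qZ/X)^J)$. Summing by parts $J$ times gives
$S_w(\alpha)\ll\|w\|X^nZ^{-J}\le\|w\|X^{n-\cc D-1}$.

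The set $\mathfrak M(Z^2)$ is a disjoint union of arcs about the reduced
$\bb a/q$, of total measure $O(Z^{4R+2}X^{-\cc D})$. Put
$\gamma_i=(\alpha_i-a_i/q)X^{d_i}$. Splitting $\bb x$ into classes modulo $q$
and comparing each sum with an integral gives
\[
S_w(\alpha)=X^nS(\bb a,q)I_w(\gamma)+O(\|w\|Z^4X^{n-1}).
\]
The error is acceptable, since $Z^{4R+6}\le X^{5/6}$. As
$\mathfrak N(Z)\supset\mathfrak M(P)$, both claims now follow from
Lemma~\ref{l:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:l1}]
Both terms in the theorem are supported on a box $|\nu_i|\ll X^{d_i}$. Let
$\phi$ be any function supported on this box with $|\phi|\le1$. Write
$\phi(\nu)=\int\hat\phi(\alpha)\e(\alpha\cdot\nu)\dd\alpha$, so that
$\int|\hat\phi|^2\ll X^{\cc D}$. Let $\phi^\sharp$ be the part of this
integral over $\mathfrak N(P)$, and put $\phi^\flat=\phi-\phi^\sharp$. By
Lemma~\ref{l:major},
\[
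\sum_{\bb x}w(\bb x/X)\phi^\sharp(\bb F(\bb x))
=X^{n-\cc D}\sum_\nu\phi(\nu)\mathfrak S(\nu)\mathfrak J_w(\tilde\nu)
+O(\|w\|X^n/P).
\]
By duality it suffices to prove the bound $O(\|w\|X^{n-\delta})$ for
\begin{equation}\label{e:flat}
\sum_{\bb x}w(\bb x/X)\phi^\flat(\bb F(\bb x))
=\sum_{\bb y}\frac1{\lfloor X\rfloor}\sum_{1\le t\le X}
w\Big(\frac{\bb y+t\bb v_1}X\Big)\phi^\flat(\bb F(\bb y+t\bb v_1)).
\end{equation}
Here $\bb y\in[-BX,BX]^n$ with $B=2+|\bb v_1|$. We divide these $\bb y$ as in
Corollary~\ref{c:bad}.

\emph{Bad points.} Fix a weight $w_0\ge0$ equal to $1$ on $[-2,2]^n$. Since
$\mathfrak N(P)-\mathfrak N(P)\subset\mathfrak N(P^2)$, Young's inequality and
Lemma~\ref{l:major} give
\begin{align*}
\sum_{\bb x}w_0(\bb x/X)|\phi^\sharp(\bb F(\bb x))|^2
&=\iint_{\mathfrak N(P)^2}\hat\phi(\alpha)\overline{\hat\phi(\alpha')}
S_{w_0}(\alpha-\alpha')\dd\alpha\dd\alpha'\\
&\le\int|\hat\phi|^2\cdot\int_{\mathfrak N(P^2)}|S_{w_0}|\ll X^n .
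\end{align*}
Hence $\sum_{|\bb x|\le2X}|\phi^\flat(\bb F(\bb x))|^2\ll X^n$. Applying
Cauchy's inequality for each $t$, the bad $\bb y$ contribute
$O(\|w\|X^{n-\eta/2})$ to \eqref{e:flat}.

\emph{Good points.} The Fourier transform of $w$ has $L^1$ norm $O(\|w\|)$. By
Fourier inversion it is therefore enough to bound
\[
\Xi=\sum_{\bb y\text{ good}}\Big|\frac1X\sum_{t\le X}z_t\,
\phi^\flat(\bb F(\bb y+t\bb v_1))\Big|
\]
for arbitrary $|z_t|\le1$. By \eqref{e:children} we have
$\bb F(\bb y+t\bb v_1)=\nu+\bb p_{\bb c}(t)$, where
$(\nu,\bb c)=\cc F_1(\bb y)$ and the $i$th entry of $\bb p_{\bb c}(t)$ is
\[
F_i^\natural(\bb v_1)t^{d_i}+\sum_{1\le j<d_i}c_{ij}t^{d_i-j},
\qquad c_{ij}\ll X^j.
\]
So $\bb c$ lies in a box with $O(X^{\cc E-\cc D})$ integer points. Each pair
$(\nu,\bb c)$ arises from at most $X^{n-\cc E+\theta}$ good $\bb y$. Cauchy's
inequality, followed by Parseval's identity in $\nu\in\Z^R$, gives
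\begin{equation}\label{e:xi}
\Xi^2\ll X^{2n-\cc E+\theta}\int_{\alpha\notin\mathfrak N(P)}|\hat\phi(\alpha)|^2
\sum_{\bb c}\Big|\frac1X\sum_{t\le X}z_t\,\e(\alpha\cdot\bb p_{\bb c}(t))\Big|^2
\dd\alpha .
\end{equation}

Put $Q=P^{1/R}=X^{2\theta}$. For each $i$ with $d_i\ge2$, Dirichlet's theorem
gives a reduced fraction $a_i/q_i$ with $q_i\le X^{d_i}/Q$ and
$|\alpha_i-a_i/q_i|\le Q/(q_iX^{d_i})$. If $\alpha\notin\mathfrak N(P)$, then
$q_i>Q$ for some such $i$. Expand the square in \eqref{e:xi}, and sum over the
coefficient $c_{i,d_i-1}$ of $t$ with the other $c_{i'j}$ fixed. The result is
\[
\ll\frac1X\sum_{|u|\le X}\min\Big\{X^{d_i-1},\frac1{\|\alpha_iu\|}\Big\}
\ll\Big(\frac1{q_i}+\frac1X\Big)\big(X^{d_i-1}+q_i\log X\big)
\ll\frac{X^{d_i-1}\log X}Q .
\]
The sum over $\bb c$ in \eqref{e:xi} is thus
$O(X^{\cc E-\cc D}Q^{-1}\log X)$. It follows that
$\Xi^2\ll X^{2n-\theta}\log X$, which completes the proof.
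\end{proof}

\section{Proof of main theorems}

\subsection{The asymptotic formula in Theorem~\ref{t:general}}
By Lemma~\ref{l:brauer}, $N_{\cc B}(X)$ is the sum of $k(\bb F(\bb x))$ over
$|\bb x|\le X$. For a weight $w$ supported in $[-2,2]^n$, Theorem~\ref{t:l1}
gives
\begin{equation}\label{e:start}
\frac{L^\Delta}{X^n}\sum_{\bb x}w(\bb x/X)k(\bb F(\bb x))
=\frac{L^\Delta}{X^{\cc D}}\sum_\nu k(\nu)\mathfrak S(\nu)\mathfrak J_w(\tilde\nu)
+O(\|w\|/L).
\end{equation}
Let $Y=L^{1/(6R)}$. Truncate $\mathfrak S$ at $q\le Y$, and replace
$\mathfrak J_w$ by a step function on $O(Y^R)$ cubes of side $1/Y$. By
Proposition~\ref{p:prog} with $q=1$, this changes \eqref{e:start} by
$O(\|w\|/Y)$. For each term of the truncated series, apply the proposition to
every cube and every class modulo $q$. The total error is
$O(\|w\|Y^{2R}L^{-1/2})=O(\|w\|/Y)$. We may then undo both approximations at
the same cost. So \eqref{e:start} equals
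\[
C_0\sum_{\beta\in\cc S}\int\mathfrak J_wK_{\infty,\beta}\cdot
\sum_{q\ge1}\sum_{\substack{\bb a\bmod q\\ \gcd(\bb a,q)=1}}S(\bb a,q)
\sum_{\bb c\bmod q}\e\Big(-\frac{\bb a\cdot\bb c}q\Big)
\prod_p\lambda_{p,\beta}(\bb c+q\Z_p^R)+O\Big(\frac{\|w\|}Y\Big).
\]
The series over $q$ converges absolutely. By the Chinese remainder theorem,
the $q$ with no prime factor above $T$ contribute
\[
\prod_{p\le T}\int\mathfrak S_p\dd\lambda_{p,\beta}
\prod_{p>T}\lambda_{p,\beta}(\Z_p^R).
\]
Since $\mathfrak S_p$ and $\mathfrak J_w$ are densities of image measures, we
have
\[
\int\mathfrak S_p\dd\lambda_{p,\beta}=\frac{\sigma_p(\beta)}{(1-1/p)^\Delta},
\qquad
\int\mathfrak J_wK_{\infty,\beta}
=\int w(\bb x)K_{\infty,\beta}(\bb F^\natural(\bb x))\dd\bb x .
\]
Letting $T\to\infty$ identifies the series with the Euler product in
\eqref{e:sigma}. As $K_{\infty,\beta}$ depends only on signs, the last
integral becomes $\sigma_\infty(\beta)$ when $w$ is replaced by the indicator
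function of $[-1,1]^n$.

Finally, let $\tau=Y^{-1/(J+1)}$. Choose weights $w_-\le w_+$ enclosing this
indicator function, with $\int(w_+-w_-)\ll\tau$ and $\|w_\pm\|\ll\tau^{-J}$.
Since $k\ge0$, we obtain $L^\Delta X^{-n}N_{\cc B}(X)=\sigma(\cc B)+O(\tau)$.
This is \eqref{e:asymp}, with $c=1/(6R(J+1))$.\qed

\subsection{Positivity and Theorem~\ref{t:proj}}\label{s:positive}
Suppose that the $F_j$ are forms, and that $k(\bb F(\bb x_0))=1$ for some
$\bb x_0\in\Z^n$. By orthogonality on the finite group $\cc S$,
\[
\sigma(\cc B)=C_0\,\#\cc S\lim_{T\to\infty}
\operatorname{vol}(\cc V_T)\prod_{p\le T}(1-1/p)^{-\Delta}.
\]
Here $\cc V_T$ is the set of $(\bb x_v)\in[-1,1]^n\times\prod_{p\le T}\Z_p^n$
such that $\cc B$ vanishes at each $\bb x_v$ and
$\prod_v\beta_v(\bb F(\bb x_v))=1$ for all $\beta\in\cc S$.

Fix a large $T_0>W_0\prod_j|F_j(\bb x_0)|$. Take $\bb x_\infty$ close to
$\bb x_0/(2|\bb x_0|)$, and $\bb x_p$ close to $\bb x_0$ for $p\le T_0$. For
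$T_0<p\le T$ take any $\bb x_p$ at which $\cc B$ vanishes and for which
$\bb F(\bb x_p)\in\Omega_p$. By \eqref{e:tame}, \eqref{e:detect} and
reciprocity at $\bb x_0$, all these points lie in $\cc V_T$. The admissible
$\bb x_p$ for $p>T_0$ have measure $(1-1/p)^\Delta A_p(1+O(p^{-2}))$. Hence
$\sigma(\cc B)>0$, and Theorem~\ref{t:general} is proved.

For Theorem~\ref{t:proj}, pull $\cc B$ back to $\mathbb A^n$. The forms
defining the components of the divisor make up a non-singular system, with
$R\le\cc D$ and $d\le2\cc D$. So \eqref{e:new} holds if $C$ is large enough.
The orders of the residue groups do not change, because the function field of
the cone over a component is purely transcendental over that of the component.
The condition $b(\bb x)=0$ is invariant under scaling. Theorem~\ref{t:main}
and M\"obius inversion therefore give the result, with the constant
$\sigma(\cc B)/(2\zeta(n))>0$.\qed

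\end{document}
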